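\documentclass[12pt]{amsart}

\usepackage{amsthm,amssymb,amsmath,amsfonts}

\newcommand{\kk}{\ensuremath{\Bbbk}}
\newcommand{\kbar}{\ensuremath{\overline{\Bbbk}}}
\newcommand{\PP}{\ensuremath{\mathbb{P}}}
\newcommand{\QQ}{\ensuremath{\mathbb{Q}}}
\newcommand{\ZZ}{\ensuremath{\mathbb{Z}}}
\newcommand{\rA}{\ensuremath{\mathrm{A}}}
\newcommand{\rD}{\ensuremath{\mathrm{D}}}
\newcommand{\rE}{\ensuremath{\mathrm{E}}}
\newcommand{\rJ}{\ensuremath{\mathrm{J}}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Proj}{Proj}

\numberwithin{equation}{section}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\theoremstyle{remark}
\newtheorem{convention}[equation]{Convention}

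\title[Rationality of log del Pezzo surfaces of rank one]{Rationality of log del Pezzo surfaces of rank one over fields of characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S$ be a del Pezzo surface with quotient singularities and geometric Picard number one over a field $\kk$ of characteristic zero. We prove that if $S$ has a smooth $\kk$-point, then it is $\kk$-rational, apart from one explicit series of surfaces which are birational to Ch\^atelet surfaces. As an application, a field of invariants of transcendence degree at most three is rational for every linear group over $\kk$ with semisimple identity component.
\end{abstract}

\maketitle

\section{Introduction}

Let $\kk$ be a field of characteristic zero. A normal projective surface $S$ over $\kk$ is called a \emph{log del Pezzo surface of rank one} if it has quotient singularities, $-K_S$ is ample, and the Picard number of $S\otimes\kbar$ is equal to $1$. These surfaces take the place of $\PP^2$ in the logarithmic minimal model program. Among them are weighted projective planes, their quotients by finite groups, and two-dimensional quotients of projective spaces by semisimple groups. All of them are rational over $\kbar$. The problem we consider is to decide which of them are rational over $\kk$.

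For smooth surfaces the question of rationality is answered by the following criterion.

\begin{theorem}[V.\,Iskovskikh, {\cite[Chapter 4]{Isk96}}]
\label{thm:criterion}
Let $Y$ be a minimal smooth projective surface over $\kk$ that is rational over $\kbar$. Then $Y$ is $\kk$-rational exactly when it has a $\kk$-point and $K_Y^2\geq 5$.
\end{theorem}

To apply it to $S$ one has to find a minimal model of a resolution of $S$, and the Picard number of the resolution can be arbitrarily large. Over $\kbar$ the surfaces in question were studied by Keel and McKernan \cite{KMcK99}, Lacini \cite{Lac24}, and Palka and Pe{\l}ka \cite{PP24}. They form many infinite series.

Over a non-closed field there are results for particular classes. Voskresenskii's theorem on two-dimensional tori \cite{Vos67} covers forms of toric surfaces. Coray and Tsfasman \cite{CT88} treated del Pezzo surfaces of degree at least $3$ with Du Val singularities, and Sawahara \cite{Saw21} studied singular del Pezzo surfaces containing an affine plane. Unirationality was recently investigated for Du Val del Pezzo surfaces by Gao \cite{Gao26}, and for weighted complete intersections by Gugiatti and Massarenti \cite{GM26}. The earlier result closest to ours is the following.

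\begin{theorem}[A.\,Trepalin, \cite{Tre14}]
\label{thm:plane}
The quotient of $\PP^2_{\kk}$ by any finite subgroup of $\mathrm{PGL}_3(\kk)$ is $\kk$-rational.
\end{theorem}

To our knowledge, there has been no answer for an arbitrary log del Pezzo surface of rank one. We give a complete answer. It involves one series of surfaces, which we call surfaces of type $\Sigma_b$, where $b\geq 2$ (see Definition~\ref{def:sigma}). Such a surface has two non-cyclic singular points, each resolved by a $(-b)$-curve meeting three $(-2)$-curves. For $b\geq3$ it has one more singular point, of type $\rA_{2b-4}$.

\begin{theorem}
\label{thm:main}
Let $S$ be a log del Pezzo surface of rank one over a field $\kk$ of characteristic zero. Then exactly one of the following holds.

{\rm(i)} The minimal resolution of $S$ has a birational morphism onto a smooth surface $Y$ with $K_Y^2\geq 5$. In this case $S$ is $\kk$-rational if and only if it has a smooth $\kk$-point.

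{\rm(ii)} The surface $S$ is of type $\Sigma_b$, its two non-cyclic singular points are conjugate over a quadratic extension $\kk(\sqrt{\delta})$, and $S$ is birational to a Ch\^atelet surface
$$
y^2-\delta z^2=f(x),
$$
where $f$ is a separable cubic polynomial and $\delta$ is not a square in any residue field of $\kk[x]/(f)$. In this case $S$ is $\kk$-unirational but not $\kk$-rational.

Every triple $(b,\delta,f)$ as in {\rm(ii)} occurs.
\end{theorem}

In particular, a smooth $\kk$-point is enough for rationality unless $S$ has exactly two non-cyclic singular points and they are conjugate.

\begin{corollary}
\label{cor:hasse}
A log del Pezzo surface of rank one with a smooth $\kk$-point is $\kk$-unirational. Over a number field, the smooth locus of every log del Pezzo surface of rank one satisfies the Hasse principle.
\end{corollary}

\begin{corollary}
\label{cor:invariants}
Let $V$ be a finite-dimensional vector space over $\kk$, and let $G\subset\mathrm{GL}(V)$ be an algebraic $\kk$-subgroup whose identity component is semisimple or trivial. If the field $\kk(V)^G$ has transcendence degree at most $3$ over $\kk$, then it is purely transcendental over $\kk$.
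\end{corollary}

For constant finite groups Corollary~\ref{cor:invariants} is proved in \cite{Tre14}. We also obtain Theorem~\ref{thm:plane} without using the classification of finite subgroups of $\mathrm{PGL}_3$, and extend it to all forms of finite quotients of weighted projective planes that have a smooth point (see Proposition~\ref{prop:cover}).

The assumptions cannot be dropped. In Theorem~\ref{thm:main} it is not enough to assume that the Picard number over $\kk$ is $1$, as minimal cubic surfaces show. Corollary~\ref{cor:invariants} fails in transcendence degree $4$ for the cyclic group of order $8$ over $\QQ$ (see \cite{Len74}). It fails in transcendence degree $3$ for tori, because there are non-rational three-dimensional tori (see \cite{Vos98}). Note also that the stably rational non-rational surfaces of \cite{BCSS85} appear in case~(ii).

We prove Theorem~\ref{thm:main} by induction on the Picard number of the minimal resolution. We extract a Galois orbit of exceptional curves and contract the second extremal ray. For a single curve over $\kbar$ this is the first step of the ``hunt'' of Keel and McKernan \cite{KMcK99}. For an orbit, the danger is that fewer curves are contracted than were extracted, so that the geometric Picard number grows. We show that the orbit can be chosen so that this does not happen, except for a few surfaces with Du Val singularities, which are treated directly. When the process ends in a fibration, the Hurwitz formula and the shape of the exceptional divisor bound the number of singular fibres of a minimal model.

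Section~\ref{sec:mmp} contains what we need about equivariant minimal models of fibred surfaces. Section~\ref{sec:sing} collects facts on the singularities. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}, in a form that also allows a finite group of automorphisms. Section~\ref{sec:quot} deals with quotients.

The notation below is used throughout.

\begin{itemize}
\item $\kk$ is a field of characteristic zero, $\kbar$ is its algebraic closure, and $\overline{X}=X\otimes\kbar$;
\item $\rho(\overline{X})$ is the geometric Picard number, and $\equiv$ is numerical equivalence;
\item a $(-n)$-curve is a smooth rational curve with self-intersection $-n$;
\item $[b_1,\dots,b_r]$ is a chain of smooth rational curves with self-intersections $-b_1,\dots,-b_r$;
\item $\rA_n$, $\rD_n$, $\rE_n$ are the Du Val singularities;
\item for odd $q\geq 3$, the singularity $\rJ_q$ is the one resolved by the chain $[3,2,\dots,2]$ of $(q-1)/2$ curves.
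\end{itemize}

\section{Equivariant minimal models of fibred surfaces}
\label{sec:mmp}

General references for this section are \cite{Isk79} and \cite{KM98}.

\begin{convention}
A $G$-surface is a geometrically integral normal projective surface over $\kk$ with an action of a finite group $G$, possibly trivial. We put $\Gamma=G\times\Gal(\kbar/\kk)$. Points, curves and fibres are taken over $\kbar$. The words \emph{invariant}, \emph{orbit} and \emph{stabilizer} refer to $\Gamma$. A morphism is \emph{equivariant} if it is defined over $\kk$ and commutes with $G$.
\end{convention}

Let $X$ be a smooth $G$-surface that is rational over $\kbar$. By a \emph{fibration} we mean an equivariant morphism $X\to B$ onto a smooth curve whose general fibre $F$ is isomorphic to $\PP^1$. The equivariant minimal model program over $B$ gives a birational morphism $X\to Y$ onto a relatively minimal conic bundle. Each singular fibre of $Y\to B$ consists of two $(-1)$-curves, and they are exchanged by some element of the stabilizer of the fibre.

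\begin{definition}
A fibre of $X\to B$ is \emph{essential} if the corresponding fibre of $Y\to B$ is singular. We denote the number of essential fibres by $s$.
\end{definition}

One has $K_Y^2=8-s$. For $G$ trivial we use the following facts.

\begin{theorem}
\label{thm:known}
Let $Y$ be a smooth projective surface over $\kk$ that is rational over $\kbar$.

{\rm(i)} If $K_Y^2\geq5$ and $Y(\kk)\neq\varnothing$, then $Y$ is $\kk$-rational.

{\rm(ii)} If $K_Y^2\geq 5$ and $\kk$ is a number field, then $Y$ satisfies the Hasse principle.

{\rm(iii)} If $Y\to\PP^1$ is a relatively minimal conic bundle with four singular fibres, then $Y$ is not $\kk$-rational. It is $\kk$-unirational if $Y(\kk)\neq\varnothing$.
\end{theorem}

Part (i) is Theorem~\ref{thm:criterion} applied to a minimal model of $Y$. For (ii) see \cite{MT86}. For (iii) see \cite[Theorem 4]{Isk79}, Theorem~\ref{thm:criterion} and \cite[Corollary 8]{KM17}.

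The next lemma is standard.

\begin{lemma}
\label{lem:fibre}
Let $\Phi$ be a reducible fibre of $X\to B$.

{\rm(i)} If $\Phi$ contains only one $(-1)$-curve, then this curve has multiplicity at least $2$.

{\rm(ii)} If $\Phi$ contains exactly two $(-1)$-curves and both have multiplicity $1$, then $\Phi$ is a chain $[1,2,\dots,2,1]$, possibly without $(-2)$-curves.
\end{lemma}

\begin{proof}
We have $K_X\cdot\Phi=-2$, and $K_X$ is non-negative on the components that are not $(-1)$-curves. This gives (i), and shows that in (ii) all other components are $(-2)$-curves. Now use that $\Phi$ has degree zero on each component. A $(-1)$-curve of multiplicity $1$ has exactly one neighbour, of multiplicity $1$. A $(-2)$-curve of multiplicity $1$ with a neighbour of multiplicity $1$ has exactly one more neighbour, again of multiplicity $1$. This gives (ii).
\end{proof}

\begin{lemma}
\label{lem:essential}
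Let $\Phi$ be an essential fibre, and let $U,U'\subset\Phi$ be the proper transforms of the two components of the fibre of $Y$.

{\rm(i)} Every invariant divisor on $X$ has even degree on $F$.

{\rm(ii)} No component of $\Phi$ of multiplicity $1$ is preserved by the stabilizer of $\Phi$.

{\rm(iii)} Suppose that $\Phi$ contains only one $(-1)$-curve. Then $U$ and $U'$ are $(-2)$-curves, and all other components of $\Phi$ have even multiplicity. There is a component $M$ meeting both $U$ and $U'$, and either $\Phi=U+2M+U'$ or $M^2\leq-2$.
\end{lemma}

\begin{proof}
The image on $Y$ of an invariant divisor has equal degrees on the two components of a singular fibre. This proves (i).

The node is the only point of the fibre of $Y$ fixed by the stabilizer. So a component preserved by the stabilizer lies over the node, and has multiplicity at least $2$. This proves (ii).

Every positive-dimensional fibre of a birational morphism of smooth surfaces contains a $(-1)$-curve. Hence in (iii) exactly one point of the fibre of $Y$ is blown up. It is fixed by the stabilizer, so it is the node. Blowing it up gives the fibre $U+2M+U'$. For the same reason at most one point of this new fibre is blown up, and that point is fixed by the stabilizer. It therefore lies on $M\setminus(U\cup U')$, and (iii) follows.
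\end{proof}

\section{Singularities of log del Pezzo surfaces of rank one}
\label{sec:sing}

From now on $S$ is a $G$-surface which is a log del Pezzo surface of rank one. Let $\pi\colon X\to S$ be the minimal resolution, and let $D=D_1+\dots+D_n$ be its reduced exceptional divisor. The surface $\overline{X}$ is rational and $K_X^2=9-n$. Write
$$
\pi^*K_S=K_X+\Delta,\qquad \Delta=\sum a_iD_i,\qquad 0\leq a_i<1.
$$
We call $a_i$ the \emph{coefficient} of $D_i$, and we put $b_i=-D_i^2\geq2$.

The divisor $D$ has simple normal crossings and rational components. Each of its connected components is a tree: either a chain, or a tree with exactly one branching curve, which has three neighbours (see \cite[Theorem 4.7]{KM98}).

If a curve $C$ is not contained in $D$, then $(K_X+\Delta)\cdot C<0$. If moreover $C^2<0$, then $C$ is a $(-1)$-curve and
\begin{equation}
\label{eq:minusone}
\Delta\cdot C<1.
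\end{equation}
Thus $D$ is the union of all curves on $\overline X$ with self-intersection at most $-2$. In the same way, a general fibre of a fibration on $X$ satisfies
\begin{equation}
\label{eq:fibre}
\Delta\cdot F<2.
\end{equation}

The equality $(K_X+\Delta)\cdot D_i=0$ can be written as
\begin{equation}
\label{eq:coeff}
2a_i=(b_i-2)(1-a_i)+\sum_{j\neq i}(D_i\cdot D_j)\,a_j.
\end{equation}
It follows that $a_i\geq 1-2/b_i$, and that the coefficients form a concave sequence along any path in $D$.

\begin{lemma}[{cf.\ \cite[Section 10]{KMcK99}}]
\label{lem:small}
If all coefficients over a singular point are less than $1/2$, then the point is Du Val or of type $\rJ_q$. For $\rJ_q$ the determinant of the chain has absolute value $q$, and the coefficient of the $(-3)$-curve is $(q-1)/2q$.
\end{lemma}

\begin{proof}
We have $b_i\leq3$ for all curves over the point. By negative definiteness, the solution of \eqref{eq:coeff} for a subtree is at most the solution for the whole tree. The value $1/2$ occurs in the solutions for the following trees: the chain $[2,3,2]$; the chains $[3,2,\dots,2,3]$, including $[3,3]$; and the chains $[3,2,\dots,2]$ with two more $(-2)$-curves attached to the last curve. So if there is a $(-3)$-curve, then it is unique, it is an end of the tree, and the tree is a chain. The last assertion is a direct computation.
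\end{proof}

Let $\Lambda\subset\Pic(\overline X)$ be the lattice spanned by the curves $D_i$, and let $d=|\Lambda^*/\Lambda|$.

\begin{lemma}
\label{lem:lattice}
{\rm(i)} The number $d\cdot K_S^2$ is the square of a rational number.

{\rm(ii)} If $p$ is a prime such that $p^2$ does not divide $d$, then $\Gamma$ acts trivially on the $p$-primary part of $\Lambda^*/\Lambda$.
\end{lemma}

\begin{proof}
The orthogonal complement of $\Lambda$ is generated by an invariant class $H$ proportional to $\pi^*K_S$. Let $\Lambda'$ be the primitive closure of $\Lambda$. The lattice $\Pic(\overline X)$ is unimodular, so the discriminant groups of $\Lambda'$ and $\ZZ H$ are equivariantly isomorphic. In particular $d=H^2\cdot[\Lambda':\Lambda]^2$. Both assertions follow.
\end{proof}

We need two results from the classification over $\kbar$.

\begin{theorem}[{\cite[Theorem 1.1]{Bel09}}]
\label{thm:four}
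The surface $\overline S$ has at most four singular points.
\end{theorem}

\begin{theorem}[{\cite{MZ88}}]
\label{thm:duval}
If $\overline S$ is singular and has only Du Val singularities, then its set of singularities is one of the following.

\smallskip
Degree at least $4$: $\rA_1$, $\rA_1+\rA_2$, $\rA_4$, $2\rA_1+\rA_3$, $\rD_5$.

\smallskip
Degree $3$: $\rA_1+\rA_5$, $3\rA_2$, $\rE_6$.

\smallskip
Degree $2$: $\rA_7$, $\rA_1+2\rA_3$, $\rA_2+\rA_5$, $3\rA_1+\rD_4$, $\rA_1+\rD_6$, $\rE_7$.

\smallskip
Degree $1$: $\rA_8$, $\rA_1+\rA_7$, $2\rA_4$, $\rA_1+\rA_2+\rA_5$, $4\rA_2$, $2\rA_1+2\rA_3$, $2\rD_4$, $\rA_3+\rD_5$, $2\rA_1+\rD_6$, $\rD_8$, $\rA_2+\rE_6$, $\rA_1+\rE_7$, $\rE_8$.
\end{theorem}

Finally we describe the series that appears in Theorem~\ref{thm:main}.

\begin{definition}
\label{def:sigma}
Let $b\geq2$ and $\nu=2b-3$. The surface $S$ is \emph{of type} $\Sigma_b$ if $\overline X$ has a $\PP^1$-fibration with two disjoint sections $E$ and $E'$ of self-intersection $-b$, and with exactly four reducible fibres:
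\begin{itemize}
\item three chains $U_i+2M_i+U_i'$ of the form $[2,1,2]$, where $U_i$ meets $E$ and $U_i'$ meets $E'$;
\item one chain $\Theta_0+\dots+\Theta_\nu$ of the form $[1,2,\dots,2,1]$, where $\Theta_0$ meets $E$ and $\Theta_\nu$ meets $E'$.
\end{itemize}
A $G$-surface of type $\Sigma_b$ is \emph{special} if the stabilizer of each of these four fibres contains an element exchanging $E$ and $E'$.
\end{definition}

Over $\kbar$ these surfaces belong to the class of surfaces of height at most $2$ studied in \cite{PP24}. The divisor $D$ consists of the two \emph{stars} $E+\sum U_i$ and $E'+\sum U_i'$ and of the chain $\Theta_1+\dots+\Theta_{\nu-1}$. The class of $F$ is determined by its intersections with $K_X$ and with the curves $D_i$, so the fibration is automatically equivariant. A reducible fibre is essential if and only if some element of its stabilizer reverses the chain. Hence $S$ is special if and only if $s=4$. Note that $K_X^2=2-\nu\leq 1$.

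\section{Rationality of log del Pezzo surfaces}
\label{sec:proof}

Theorem~\ref{thm:main} will be deduced from the following equivariant statement.

\begin{definition}
The $G$-surface $S$ is \emph{ordinary} if there is an equivariant birational morphism from $X$ onto a smooth surface $Y$ with $K_Y^2\geq5$.
\end{definition}

\begin{theorem}
\label{thm:equivariant}
Every $G$-surface which is a log del Pezzo surface of rank one is ordinary or special.
\end{theorem}

\subsection{Surfaces with a fibration}
Suppose that $X$ has a fibration, and let $D_{\mathrm{hor}}$ be the sum of the components of $D$ that are not contained in fibres.

\begin{proposition}
\label{prop:fibration}
{\rm(i)} If $D_{\mathrm{hor}}\cdot F$ is odd, or if $D_{\mathrm{hor}}$ is irreducible, then $s\leq3$.

{\rm(ii)} If $D_{\mathrm{hor}}$ is an orbit of two sections, then either $s\leq3$ or $S$ is special.

In particular, in all these cases $S$ is ordinary or special.
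\end{proposition}

\begin{proof}
If $D_{\mathrm{hor}}\cdot F$ is odd, then $s=0$ by Lemma~\ref{lem:essential}(i).

For a reducible fibre $\Phi$ let $\sigma(\Phi)\geq1$ be the number of $(-1)$-curves in $\Phi$. All other components of $\Phi$ lie in $D$. Let $m$ be the number of components of $D_{\mathrm{hor}}$. Computing $\rho(\overline X)=n+1$ by means of the fibration, we get
\begin{equation}
\label{eq:sigma}
\sum_\Phi\bigl(\sigma(\Phi)-1\bigr)=m-1.
\end{equation}

Let $D_{\mathrm{hor}}=E$ be irreducible, and put $h=E\cdot F$. By \eqref{eq:sigma}, Lemma~\ref{lem:essential}(iii) applies to every essential fibre. The curve $E$ is invariant, so $E\cdot U=E\cdot U'$, and this number is $0$ or $1$. Since $E$ has at most three neighbours in $D$, it equals $1$ for at most one essential fibre. The other components have even multiplicity. Therefore an essential fibre contains at most $h/2$ points of $E$, except for at most one fibre, which contains at most $h/2+1$ points. The Hurwitz formula for the rational curve $E$ gives
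$$
2h-2\geq \frac{sh}{2}-1.
$$
Hence $s\leq 3$.

Now let $D_{\mathrm{hor}}=E+E'$ be an orbit of two sections, and suppose that $s\geq4$. By \eqref{eq:sigma} there is one fibre $\Theta$ with $\sigma(\Theta)=2$, and $\sigma=1$ for the other reducible fibres. In each of the latter, $E$ meets a component of $D$ by Lemma~\ref{lem:fibre}(i). So there are at most three of them. It follows that there are exactly four reducible fibres and that all of them are essential.

Both $E$ and $E'$ are then branching curves of $D$. They lie in different connected components of $D$ and have no neighbours in $D\cap\Theta$. By Lemma~\ref{lem:essential}(iii), each of the three fibres with $\sigma=1$ has the form $U+2M+U'$, because otherwise $M$ would lie in $D$ and connect $E$ with $E'$. Moreover, one of $U$, $U'$ meets $E$ and the other meets $E'$.

The components of $\Theta$ meeting $E$ and $E'$ are $(-1)$-curves of multiplicity $1$. They are distinct by Lemma~\ref{lem:essential}(ii). By Lemma~\ref{lem:fibre}(ii), $\Theta$ is a chain $[1,2,\dots,2,1]$. Let it have $\nu+1$ components, and let $E^2=E'^2=-b$. Contract over $\kbar$ all components of fibres that do not meet $E$. The sections remain disjoint, and their self-intersections on the resulting ruled surface are $-b$ and $-b+3+\nu$. Hence $\nu=2b-3$, and $S$ is special.
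\end{proof}

\subsection{The link defined by an orbit}
\label{sub:link}
Let $O$ be the sum of an orbit of components of $D$. Denote by $m$ the number of these components and by $a$ their coefficient. Let $X\to T$ be the contraction of $D-O$. We use the same letters for curves on $X$ and their images on $T$.

The divisor $K_T+aO$ is the pull-back of $K_S$. The divisor $O$ has the same degree on all its components, and this degree is negative. So for small $\varepsilon>0$ the pair $(T,(a+\varepsilon)O)$ is Kawamata log terminal and $-(K_T+(a+\varepsilon)O)$ is ample.

The invariant Picard number of $T$ is $2$. One extremal ray of the invariant cone of curves is spanned by $O$. Let $R$ be the other one. Then $O\cdot R>0$ and $(K_T+aO)\cdot R<0$, so $K_T\cdot R<0$. We call the equivariant contraction
$$
\psi\colon T\to Z
$$
of the ray $R$ the \emph{link} defined by $O$. There are two possibilities.

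If $Z$ is a curve, then $X\to Z$ is a fibration with $D_{\mathrm{hor}}=O$.

If $\psi$ is birational, then it contracts a single orbit of curves. Each of them meets $O$ on $T$ and is a $(-1)$-curve on $X$. If there are $l$ of them, then $\rho(\overline Z)=1+m-l$, so $l\leq m$. The surface $Z$ has quotient singularities. Its invariant Picard number is $1$, so $-(K_Z+a\psi_*O)$ and $-K_Z$ are ample. The morphism $X\to Z$ factors through the minimal resolution $X_Z$ of $Z$, and $\rho(\overline X_Z)<\rho(\overline X)$.

\begin{definition}
The orbit $O$ is \emph{admissible} if either $\psi$ is birational and $\rho(\overline Z)=1$, or $Z$ is a curve and one has $m=1$ or $O\cdot F\leq3$.
\end{definition}

In the first case $Z$ is again a log del Pezzo surface of rank one. In the second case Proposition~\ref{prop:fibration} applies. An invariant component of $D$ is always admissible.

\begin{lemma}
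\label{lem:bad}
Suppose that each connected component of $D-O$ meets at most one component of $O$. Suppose also that $\psi$ is birational and $\rho(\overline Z)>1$. Let $C\subset X$ be one of the $(-1)$-curves contracted by $\psi$. Then the stabilizer of $C$ preserves no component of $O$, and one of the following holds on $X$.

{\rm(i)} The curve $C$ meets at least two components of $O$.

{\rm(ii)} There is a curve $D_i\subset D-O$ with $b_i\geq3$ and $a_i<1/2$ that lies in the same connected component of $D$ as some component of $O$.
\end{lemma}

\begin{proof}
The stabilizer $\Gamma_C$ has index $l$ in $\Gamma$. If it preserved a component of $O$, then $m$ would divide $l$. This is impossible because $l<m$. In particular, if $C$ meets $O$ on $X$, then (i) holds.

Otherwise, since $C$ meets $O$ on $T$, it meets a curve $D_i$ in a connected component of $D-O$ adjacent to some component $E$ of $O$. Choose $g\in\Gamma_C$ with $gE\neq E$. By the assumption on $O$ we have $gD_i\neq D_i$. The curve $C$ meets both $D_i$ and $gD_i$, so $a_i<1/2$ by \eqref{eq:minusone}. The divisor $D_i+2C+gD_i$ is contracted on $Z$. Its square is negative, and therefore $b_i\geq3$.
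\end{proof}

\subsection{Surfaces having a large coefficient}

\begin{proposition}
\label{prop:large}
If some coefficient is at least $1/2$, then there is an admissible orbit with $a\geq1/2$.
\end{proposition}

\begin{proof}
Take a singular point over which some coefficient is at least $1/2$. By concavity, the curves over this point with coefficient at least $1/2$ form a subtree. A finite tree has a canonical centre, consisting of one vertex or of two adjacent vertices. Let $O$ be the orbit of a curve in the centre of our subtree. The part of $O$ over any singular point is connected or empty. So each connected component of $D-O$ meets at most one component of $O$.

If $Z$ is a curve, then $O\cdot F\leq3$ by \eqref{eq:fibre}. Suppose that $\psi$ is birational and $\rho(\overline Z)>1$. Case (i) of Lemma~\ref{lem:bad} contradicts \eqref{eq:minusone}. In case (ii), consider the path in $D$ from $D_i$ to a component of $O$, and let $D_j$ be the curve following $D_i$. By \eqref{eq:coeff} we have
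$$
a_j\leq 3a_i-1<a_i.
$$
By concavity the coefficients decrease along the whole path. So $a<a_i<1/2$, a contradiction.
\end{proof}

\subsection{Surfaces with small coefficients}

\begin{proposition}
\label{prop:small}
Suppose that $D$ has no invariant component, that all coefficients are less than $1/2$, and that $\Delta\neq0$. Then there is an admissible orbit such that either $m=3$ and $a\geq1/3$, or $K_X^2=1$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:small}, the singular points that are not Du Val have types $\rJ_q$. None of them is invariant, since each has a unique $(-3)$-curve over it. Let $O$ be an orbit of $(-3)$-curves, so that $a\geq1/3$. Lemma~\ref{lem:bad} applies to $O$, and its case (ii) cannot occur. So if $\psi$ is birational and $\rho(\overline Z)>1$, then by \eqref{eq:minusone} there is a $(-1)$-curve $C$ such that
\begin{equation}
\label{eq:two}
C\cdot O=2\quad\text{and $C$ meets two components of $O$.}
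\end{equation}

Suppose that $O$ can be chosen with $m=3$. In the situation \eqref{eq:two} the stabilizer of $C$ would preserve the third component of $O$, contrary to Lemma~\ref{lem:bad}. If $Z$ is a curve, then $O\cdot F$ is divisible by $3$ and is less than $6$ by \eqref{eq:fibre}. Hence $O$ is admissible.

Suppose now that there is no such orbit. By Theorem~\ref{thm:four} the points of types $\rJ_q$ form one or two pairs of isomorphic points. We have $K_S^2=9-n+K_X\cdot\Delta$. A pair $2\rJ_q$ contributes $q-1$ to $n$, contributes $1-1/q$ to $K_X\cdot\Delta$, and contributes the factor $q^2$ to $d$.

If the singularities are $2\rJ_q+2\rJ_{q'}$ with $q\leq q'$, then $d$ is a square and
$$
K_S^2=13-q-q'-\frac1q-\frac1{q'}.
$$
This is positive only for the pairs $(3,3)$, $(3,5)$, $(3,7)$, $(3,9)$, $(5,5)$, $(5,7)$. The values are
$$
\frac{19}{3},\quad\frac{67}{15},\quad\frac{53}{21},\quad\frac59,\quad\frac{13}5,\quad\frac{23}{35}.
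$$
None of them is a square, which contradicts Lemma~\ref{lem:lattice}(i).

So there is one pair $2\rJ_q$, and there are at most two Du Val points. A Du Val point whose type occurs only once is invariant. It has type $\rA_{2i}$, since otherwise $D$ would have an invariant component. Hence the number $r$ of curves over the Du Val points is even. The number $K_S^2=11-q-r-1/q$ is positive only in the cases shown in the table. The numbers in parentheses are the contributions of the Du Val points to $d$.

\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{c|l|cccc}
$r$ & Du Val points & $q=3$ & $q=5$ & $q=7$ & $q=9$\\
\hline
$0$ & none $(1)$ & $23/3$ & $29/5$ & $27/7$ & $17/9$\\
$2$ & $\rA_2\ (3)$, $2\rA_1\ (4)$ & $17/3$ & $19/5$ & $13/7$ & \\
$4$ & $\rA_4\ (5)$, $2\rA_2\ (9)$ & $11/3$ & $9/5$ & & \\
$6$ & $\rA_6\ (7)$, $\rA_2+\rA_4\ (15)$, $2\rA_3\ (16)$ & $5/3$ & & &
\end{tabular}
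\end{center}

\noindent
Lemma~\ref{lem:lattice}(i) leaves two possibilities: $2\rJ_3+\rA_2+\rA_4$ and $2\rJ_5+\rA_4$.

In the first case $d=135$. Since $D$ has no invariant component, some element of $\Gamma$ reverses the chain over the point $\rA_4$. It acts as $-1$ on the $5$-primary part of $\Lambda^*/\Lambda$. This contradicts Lemma~\ref{lem:lattice}(ii).

In the second case $K_X^2=1$, $K_S^2=9/5$, $m=2$ and $a=2/5$. All intersection numbers on $\overline S$ lie in $\frac15\ZZ$. For every curve $L\subset\overline S$ we have $(5K_S\cdot L)^2=9\cdot 5L^2$. Therefore
$$
K_S\cdot L\in\tfrac35\ZZ.
$$
A curve as in \eqref{eq:two} would satisfy $0<-K_S\cdot\pi_*C\leq1/5$, which is impossible. If $Z$ is a curve, then $O\cdot F$ is even and $2-\frac25\,O\cdot F$ is a positive element of $\frac35\ZZ$. This gives $O\cdot F=2$. Hence $O$ is admissible.
\end{proof}

\subsection{Surfaces with Du Val singularities}

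\begin{proposition}
\label{prop:duval}
If $\Delta=0$ and $D$ has no invariant component, then $S$ is ordinary or special.
\end{proposition}

\begin{proof}
We may assume that $K_X^2\leq4$. As above, a type of singularity that occurs exactly once must be $\rA_{2i}$. Theorem~\ref{thm:duval} leaves the following sets of singularities:
$$
3\rA_2,\qquad \rA_8,\qquad 2\rD_4,\qquad 2\rA_4,\qquad 2\rA_1+2\rA_3,\qquad 4\rA_2.
$$

In the case $3\rA_2$ the surface $\overline S$ is the cubic $xyz=w^3$. It contains exactly three lines, and their proper transforms are disjoint $(-1)$-curves. Contracting them gives a surface of degree $6$.

In the other five cases $K_X^2=1$. Blow up the base point of $|-K_X|$. We get an elliptic surface with an invariant zero section, and $D$ consists of the components of fibres that miss this section. The Mordell--Weil group is finite of order $\sqrt d$ (see \cite{MP86}), that is, of order $3$, $4$, $5$, $8$, $9$ respectively. In characteristic zero, distinct torsion sections are disjoint. So the non-zero sections give an invariant set of $\sqrt d-1$ disjoint $(-1)$-curves on $X$. Contracting them gives a surface of degree $\sqrt d$. This settles the last three cases.

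For the remaining two we use the height formula \cite{Shi90}. It says that the contributions of the reducible fibres to the height of a non-zero torsion section add up to $2$.

In the case $\rA_8$, a section meeting the $i$-th curve of the chain has contribution $i(9-i)/9$. The two non-zero sections are opposite, so they meet the third and the sixth curves. After the sections are contracted, these curves form an invariant pair of disjoint $(-1)$-curves. Contracting this pair gives a surface of degree $5$.

In the case $2\rD_4$, each fibre contributes at most $1$. So each non-zero section $M_i$ meets an end $U_i$ of the first tree and an end $U_i'$ of the second. Different sections meet different ends, since their difference is a non-zero section. The divisors $U_i+2M_i+U_i'$ on $X$ are disjoint and nef, have square zero and have anticanonical degree $2$. Hence they are fibres of a fibration. The central curves of the two trees are sections and form one orbit, so Proposition~\ref{prop:fibration}(ii) applies.
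\end{proof}

\subsection{Links onto special surfaces}
If $Z$ is ordinary, then so is $S$, because $X$ maps onto $X_Z$. For special surfaces we need an argument.

\begin{proposition}
\label{prop:special}
Suppose that the link defined by $O$ is birational and that $Z$ is a special log del Pezzo surface of rank one. Suppose also that one of the following holds:

{\rm(a)} $m=1$;

{\rm(b)} $a\geq1/2$;

{\rm(c)} $m=3$ and $a\geq1/3$;

{\rm(d)} $K_X^2=1$.

\noindent
Then $S$ is special.
\end{proposition}

\begin{proof}
We use the notation of Definition~\ref{def:sigma} for the surface $X_Z$. Case (d) does not occur, because $K_X^2<K_{X_Z}^2\leq1$.

Let $\tau\colon X\to X_Z$ be the induced morphism. Every $(-1)$-curve contracted by $\tau$ is one of the $m$ curves contracted by $\psi$. Hence $\tau$ is an isomorphism over the complement of an invariant set of at most $m$ points.

The fibration on $X_Z$ gives a fibration on $X$ with $s=4$. The proper transforms of $E$, $E'$, $U_i$, $U_i'$ lie in $D$. Each component of $D-O$ is contracted on $Z$, so it is either contained in a fibre or is the proper transform of $E$ or $E'$. If $O$ is contained in fibres, then $S$ is special by Proposition~\ref{prop:fibration}(ii).

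Assume that $O\cdot F>0$. We shall get a contradiction. By Lemma~\ref{lem:essential}(i) the number $O\cdot F$ is even. It is also divisible by $m$, and it is less than $2/a$ when $a>0$. This excludes (c). In case (b) it shows that either $m=1$, or $O$ consists of two sections.

\smallskip
\emph{The case of two sections.}
On $X_Z$ each section meets $U_i+U_i'$ once. The image of $O$ is invariant and the fibres are essential, so it meets each of the six disjoint curves $U_i$, $U_i'$. At least four of these six curves contain no point blown up by $\tau$. On $X$, each of these four joins one of $E$, $E'$ to one of the two components of $O$. A graph with four vertices and four edges contains a cycle. This is impossible in $D$.

\smallskip
\emph{The case $m=1$.}
Let $H=\tau(O)$. The only point blown up by $\tau$ is invariant, so it does not lie on the two stars. If $H$ met one star, it would meet both, and $D$ would have a connected component with two branching curves. Hence $H$ is disjoint from the stars.

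Put $e=H\cdot M_1$, so that $H\cdot F=2e$. The map from the rational curve $O$ to the base has three fibres in which all points have even multiplicity. The Hurwitz formula gives $4e-2\geq3e$, so $e\geq2$.

Consider on $X_Z$ the class
$$
N=E+E'+\tfrac12\sum_{i=1}^3(U_i+U_i').
$$
Intersecting with $E$ and with the components of fibres, one checks that $-K_{X_Z}\equiv N+\frac12F$ and $N^2=-\nu$. Since $H\cdot N=0$, we get
\begin{equation}
\label{eq:KH}
-K_{X_Z}\cdot H=e.
\end{equation}
The class $H-eN$ is orthogonal to $F$ and to all $U_i$, $M_i$, $U_i'$. So $H-eN\equiv\sum c_j\Theta_j$ for some rational numbers $c_j$. For $0\leq j<\nu$ put $p_j=H\cdot(\Theta_0+\dots+\Theta_j)$. Then $0\leq p_j\leq2e$, and intersecting with $\Theta_0+\dots+\Theta_j$ gives $c_{j+1}-c_j=p_j-e$. Therefore
$$
H^2-\nu e^2=(H-eN)^2=-\sum_{j=0}^{\nu-1}(p_j-e)^2.
$$
Some element of $\Gamma$ reverses the chain $\Theta_0+\dots+\Theta_\nu$, so $p_j=e$ for $j=(\nu-1)/2$. It follows that
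\begin{equation}
\label{eq:HH}
H^2=\sum_{j=0}^{\nu-1}p_j(2e-p_j)\geq e^2.
\end{equation}

Let $H_Z$ be the image of $H$ on $Z$. It passes only through smooth and Du Val points, so $-K_Z\cdot H_Z=e$. Also $H_Z^2\geq H^2$. As $-(K_Z+aH_Z)$ is ample, we obtain
\begin{equation}
\label{eq:aH}
aH^2<e.
\end{equation}
Hence $a<1/2$, and the self-intersection $O^2$ on $X$ is $-2$ or $-3$.

Let $\mu_i$ be the multiplicities of $H$ at the successive centres of the blow-ups composing $\tau$. By \eqref{eq:KH},
$$
\sum\mu_i=e+K_X\cdot O,\qquad \sum\mu_i^2=H^2-O^2.
$$
If $O^2=-2$, then $\sum\mu_i=e$ and $\sum\mu_i^2\geq e^2+2$, which is impossible. If $O^2=-3$, then $a\geq1/3$, so $e^2\leq H^2<3e$ by \eqref{eq:HH} and \eqref{eq:aH}. Thus $e=2$. By adjunction $H^2$ is even, so $H^2=4$. Then $\sum\mu_i=3$ and $\sum\mu_i^2=7$. There are no such non-negative integers.
\end{proof}

\subsection{End of the proof}

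\begin{proof}[Proof of Theorem~\ref{thm:equivariant}]
We use induction on $\rho(\overline X)$. If $\Delta=0$ and $D$ has no invariant component, then Proposition~\ref{prop:duval} applies. This includes the case $D=0$.

Otherwise there is an admissible orbit satisfying one of the conditions (a)--(d) of Proposition~\ref{prop:special}. Indeed, we take an invariant component of $D$ if there is one, and use Proposition~\ref{prop:large} or Proposition~\ref{prop:small} if there is none. Let $\psi\colon T\to Z$ be its link. If $Z$ is a curve, we apply Proposition~\ref{prop:fibration}. If not, then $Z$ is ordinary or special by induction. In the first case $S$ is ordinary, and in the second it is special by Proposition~\ref{prop:special}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $G$ to be trivial. If $S$ is ordinary, then (i) holds by Theorem~\ref{thm:known}(i).

Let $S$ be special. The sections $E$ and $E'$ are conjugate over a quadratic extension $\kk(\sqrt\delta)$. The fibre $\Theta_0+\dots+\Theta_\nu$ is defined over $\kk$. So the base of the fibration is $\PP^1_{\kk}$, and we can choose a coordinate $x$ which is infinite on this fibre.

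The generic fibre is a conic with a point over $\kk(\sqrt\delta)(x)$. It can be written as $y^2-\delta z^2=f(x)$ with a square-free polynomial $f$. A monic irreducible factor of $f$ whose residue field contains $\sqrt\delta$ is a norm from $\kk(\sqrt\delta)[x]$, so we may remove all such factors. After that, the essential fibres with $x\neq\infty$ lie exactly over the roots of $f$. Hence $\deg f=3$. The relatively minimal model has four singular fibres, and the node of its fibre at infinity is a $\kk$-point. By Theorem~\ref{thm:known}(iii), we get (ii).

A $\kk$-unirational surface has a smooth $\kk$-point, so (i) and (ii) exclude each other.

It remains to realize a given triple $(b,\delta,f)$. The standard smooth model of the surface $y^2-\delta z^2=f(x)$ is a relatively minimal conic bundle with four singular fibres, one of them at infinity. It has two disjoint conjugate sections $E$, $E'$ with self-intersection $-2$, which meet different components of each singular fibre. Blow up the nodes of the three fibres over the roots of $f$. Then, $b-2$ times in succession, blow up the two points where $E$ and $E'$ meet the fibre at infinity. We get a smooth surface over $\kk$ with the configuration of Definition~\ref{def:sigma}. Its geometric Picard number is $\nu+8$.

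The two stars and the chain $\Theta_1+\dots+\Theta_{\nu-1}$ have $\nu+7$ components in total, and they contract to quotient singularities. The resulting surface $S$ has $\rho(\overline S)=1$. If $a<1$ is the coefficient of $E$, then $-K_S\cdot\pi_*F=2-2a>0$. So $-K_S$ is ample, and $S$ is as required.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hasse}]
The first assertion is immediate from Theorem~\ref{thm:main}. For the second, note that in case (ii) there is always a smooth $\kk$-point. In case (i), suppose that $S$ has smooth points over all completions of $\kk$. Then $Y$ has points over all completions. By parts (ii) and (i) of Theorem~\ref{thm:known}, $Y$ is $\kk$-rational. So $S$ has a smooth $\kk$-point.
\end{proof}

\section{Rationality of quotients}
\label{sec:quot}

We show that surfaces of type $\Sigma_b$ do not occur among the quotients mentioned in the introduction.

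\begin{proposition}
\label{prop:cover}
Let $S$ be a log del Pezzo surface of rank one. Suppose that there is a finite surjective morphism $\varphi\colon S_0\to\overline S$, where $S_0$ is a normal projective surface over $\kbar$ with $\Cl(S_0)\cong\ZZ$. Then $S$ is not of type $\Sigma_b$. In particular, $S$ is $\kk$-rational if it has a smooth $\kk$-point.
\end{proposition}

\begin{proof}
Suppose that $S$ is of type $\Sigma_b$. Let $P,P'\in\overline S$ be the images of $E$ and $E'$. Over $\kbar$, choose a coordinate $u$ on the base of the fibration which takes the values $0$, $\infty$, $1$ on the curves $M_1$, $M_2$, $\Theta_0$ respectively. It defines a morphism $\overline S\setminus\{P,P'\}\to\PP^1$, and its divisor on $\overline S$ is $2(M_1-M_2)$. The group $\Cl(S_0)$ has no torsion, so $\varphi^*u=w^2$ for a rational function $w$ on $S_0$. Hence $\varphi$ factors through the normalization $S'$ of $\overline S$ in the quadratic extension given by $w^2=u$.

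On $S'$ take the curve over $\Theta_0$ on which $w=1$, and the curve over $\Theta_\nu$ on which $w=-1$. They can meet only over $P$ or $P'$. But the image of $\Theta_0$ on $\overline S$ does not contain $P'$, and the image of $\Theta_\nu$ does not contain $P$. So the two curves are disjoint, and so are their preimages on $S_0$. This is impossible, because every curve on $S_0$ has an ample multiple.
\end{proof}

The proposition applies when $S_0$ is a weighted projective plane. For $S_0=\PP^2$ it gives Theorem~\ref{thm:plane}.

\begin{proof}[Proof of Corollary~\ref{cor:invariants}]
The identity component $G^0$ has no non-trivial characters over $\kbar$. Therefore the graded ring $R=\kbar[V]^{G^0}$ is factorial, and $\kk(V)^G$ is the field of fractions of $\kk[V]^G$ (see \cite[\S3]{PV94}). We may assume that the transcendence degree is positive. Put
$$
S=\Proj\kk[V]^G.
$$
Then $\kk(V)^G\cong\kk(S)(t)$, so it is enough to show that $S$ is $\kk$-rational. It is dominated by $\PP(V)$, so it is $\kk$-unirational and has a smooth $\kk$-point. If $\dim S\leq1$, we are done by L\"uroth's theorem.

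Let $\dim S=2$. Since $R$ is factorial, the class group of the surface $S_0=\Proj R$ is isomorphic to $\ZZ$ (see \cite{Mor77}). The surface $\overline S$ is a quotient of $S_0$ by a finite group, so $\rho(\overline S)=1$.

Recall that a normal projective variety $W$ is of Fano type if there is an effective $\QQ$-divisor $\Xi$ such that $(W,\Xi)$ is Kawamata log terminal and $-(K_W+\Xi)$ is ample. By \cite{BGLM24}, a projective GIT quotient of a variety of Fano type by a reductive group is again of Fano type. This applies to $\overline S$. Hence $\overline S$ has quotient singularities, and $-K_S$ is ample because $\rho(\overline S)=1$. Now $S$ is $\kk$-rational by Proposition~\ref{prop:cover}.
\end{proof}

\end{document}
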